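\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title[$\F_p(\R^d)$ determines $d$]{The Lipschitz free $p$-space $\F_p(\R^d)$ determines the dimension $d$ for $0<p\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\F_p(\R^n)$ is not isomorphic to a complemented subspace of $\F_p(\R^d)$ when $n>d$ and $0<p\le1$. In particular, the Banach spaces $\F(\R^2)$ and $\F(\R^3)$ are not isomorphic. We also extend the two main theorems of Albiac, Ansorena, C\'uth and Doucha in \cite{Source}. They proved that $\F_p(\Z)\not\simeq\ell_p$ for $p<1$; we show that, for $p<1$ and $n>d$, the space $\F_p(\Z^n)$ is not even locally complemented in $\F_p(\R^d)\oplus L_p$, so the spaces $\F_p(\Z^n)$ are mutually non-isomorphic. They proved that $\F_p(\R^d)$ has a Schauder basis for $0<p\le 1$; we show that so does $\F_p(\MM)$ for every infinite set $\MM\subset\R^d$.
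\end{abstract}

\maketitle

\section{Introduction and background}
\noindent Let $0<p\le1$ and let $\MM$ be a metric space with base point $0$. The \emph{Lipschitz free $p$-space} $\F_p(\MM)$ is the $p$-Banach space generated by an isometric copy $\delta(\MM)$ of $\MM$, with $\delta(0)=0$, subject to one requirement: each Lipschitz map $f$ from $\MM$ to a $p$-Banach space with $f(0)=0$ factors as $f=T_f\circ\delta$, where $T_f$ is a linear operator of norm $\Lip(f)$. For $p=1$ this is the usual Lipschitz free space $\F(\MM)$.

The spaces with $p<1$ go back to Albiac and Kalton \cite{AK}, and their theory was built by Albiac, Ansorena, C\'uth and Doucha in \cite{AACD1,AACD2,AACD3,Source}. We begin with the results from those papers that we will use or improve. Unless otherwise stated, $0<p\le 1$.

\begin{enumerate}[label={\textbf{(A.\arabic*)}},leftmargin=*]
\item\label{A:env} The Banach envelope of $\F_p(\MM)$ is $\F(\MM)$ (\cite[Proposition 4.20]{AACD1}). So, if $\F_p(\NN)$ is complemented in $\F_p(\MM)$, then $\F(\NN)$ is complemented in $\F(\MM)$.
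\item\label{A:iso} $\F_p(\R^d)\simeq\F_p([0,1]^d)\simeq\F_p(S^d)\simeq\ell_p(\F_p(\R^d))$, where $S^d$ is the unit sphere of $\R^{d+1}$ (\cite[Theorem 4.15, Corollary 4.17 and Theorem 4.21]{AACD3}; see also \cite{Kaufmann}).
\item\label{A:doubling} If $0\in\NN\subset\MM$ and $\NN$ is doubling, the canonical map from $\F_p(\NN)$ to $\F_p(\MM)$ has a left inverse, with norm bounded in terms of $p$ and the doubling constant of $\NN$ (\cite[Theorem 5.1]{AACD3}; see \cite{LN} for $p=1$).
\item\label{A:lp} If $\MM$ is infinite, $\ell_p$ is complemented in $\F_p(\MM)$ (\cite[Theorem 3.1]{AACD2}). Hence $\F_p(\MM)\oplus\ell_p(\Gamma)\simeq\F_p(\MM)$ for every finite or countable set $\Gamma$.
\item\label{A:notlp} If $p<1$ and the sets $\{0,\dots,k\}$, $k\in\N$, embed in $\MM$ with uniformly bounded distortion, then $\F_p(\MM)$ is not isomorphic to a locally complemented subspace of any $L_p(\mu)$. In particular, $\F_p(\Z)\not\simeq\ell_p$ (\cite[Theorem 2.12]{Source}).
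\item\label{A:basis} $\F_p([0,1]^d)$ and $\F_p(\R^d)$ have Schauder bases (\cite[Theorems 3.8 and 3.9]{Source}).
\end{enumerate}

The last two items are the main theorems of \cite{Source}. One can read \ref{A:notlp} as saying that free $p$-spaces distinguish dimension one from dimension zero. This leaves two problems.

\begin{enumerate}[label={\textbf{(Q.\alph*)}},leftmargin=*]
\item\label{QA} Do the spaces $\F_p(\R^d)$, or the spaces $\F_p(\Z^d)$, distinguish all dimensions?
\item\label{QB} Does \ref{A:basis} hold for arbitrary infinite subsets of $\R^d$?
\end{enumerate}

Problem \ref{QA} contains \cite[Questions 4.3 and 4.4]{Source}, and for $p=1$ it is older. Naor and Schechtman \cite{NS}, using a method of Kislyakov \cite{Kislyakov}, proved that $\F(\R^2)$ does not embed in $\F(\R)=L_1$. More recently, Mason \cite{Mason} separated $\F(\R^d)$ from $\F(\ell_2)$ by means of the Dunford--Pettis property, and Kania and K\c{a}kol \cite{KK} separated $\F(\R^2)$ from $\F(\R\times\Z)$. To our knowledge, no two finite dimensions larger than one had been distinguished for any $p$. The case $p=1$ is recorded as open in \cite{Aliaga} and in \cite[Problem 1]{Mason}.

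In Section~\ref{sec:Rn} we solve \ref{QA} for $\R^d$ in the whole range $0<p\le 1$: if $n>d$, then $\F_p(\R^n)$ is not complemented in $\F_p(\R^d)$ (Theorem~\ref{thm:main}). The proof also shows that the Banach spaces $C^1([0,1]^d)$, $d\in\N$, are mutually non-isomorphic. That $C^1([0,1])$ differs from the others is a theorem of Henkin \cite{Henkin}.

In Section~\ref{sec:Zn} we extend \ref{A:notlp} to every pair of dimensions (Theorem~\ref{thm:grids}). This solves \ref{QA} for $\Z^d$ when $p<1$; for $\Z^d$ and $p=1$ we do not solve it. We also show that, for $p<1$, complementation cannot be dropped from our statements, because $\F_p(\R^d)$ embeds in $\ell_p$ (Theorem~\ref{thm:embed}). This answers \cite[Question 4.1]{Source}. It was known that $\F_p(\R^d)$ is $\ell_p$-saturated and has the strong Schur $p$-property \cite{AAC}.

For $p=1$, problem \ref{QB} originates in the paper \cite{HP} by H\'ajek and Perneck\'a, where a basis of $\F(\R^d)$ was first constructed. Bases were known for special classes of sets, such as those with non-empty interior \cite{Kaufmann,Source} and nets \cite{AACD2,HM}, while Novotn\'y \cite{Novotny} found a planar set whose free space has no basis given by retractions. Section~\ref{sec:basis} answers \ref{QB} in the affirmative (Theorem~\ref{thm:basis}).

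\subsection{Terminology}
Spaces are real, operators are linear and bounded, and $\R^d$ carries the Euclidean norm $|\cdot|$. The Lebesgue measure of a set $E$ is $|E|$. We put $\N_k=\{0,\dots,k\}$, and we fix a free ultrafilter $\UU$ on $\N$.

We say that $X$ is \emph{complemented in} $Y$ if there are operators $A\colon X\to Y$ and $B\colon Y\to X$ with $BA=\Id_X$. Following Kalton \cite{Kalton84}, a subspace $X$ of $Y$ is \emph{locally complemented} if there is a constant $K$ with this property: for each finite-dimensional $V\subset Y$ and each $\varepsilon>0$, some operator $P_{V,\varepsilon}\colon V\to X$ of norm at most $K$ satisfies $\|P_{V,\varepsilon}x-x\|\le\varepsilon\|x\|$ on $V\cap X$.

Changing the base point, or passing to a dense subset, does not change $\F_p(\MM)$. The \emph{molecules} of $\F_p(\R^d)$ are the vectors $m(u,v)=(\delta(u)-\delta(v))/|u-v|$, $u\ne v$. If $\gamma$ is finitely supported, that is, $\gamma\in\spn\delta(\R^d)$, then $\|\gamma\|^p$ is the infimum of $\sum_i|a_i|^p$ over the finite expansions $\gamma=\sum_ia_im_i$ into molecules (see \cite[\S4]{AACD1}).

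The dual of $\F(\R^d)$ is the space $\Lip_0(\R^d)$ of Lipschitz functions vanishing at $0$. On its bounded sets, weak* convergence is pointwise convergence, and integration by parts shows that it implies weak* convergence of the gradients in $L_\infty$. Any Lipschitz function $h$ is regarded as an element of $\Lip_0(\R^d)$ by subtracting $h(0)$.

\section{The space $\F_p(\R^n)$ is not isomorphic to $\F_p(\R^d)$}\label{sec:Rn}
\noindent The feature that separates these spaces is the rank of a matrix. An operator between spaces of Lipschitz functions acts on smooth gradients through a kernel of matrix-valued measures. If an operator on $\Lip_0(\R^n)$ factors suitably through $\Lip_0(\R^d)$, the part of its kernel carried by the diagonal is an average of $n\times n$ matrices of rank at most $d$. By inserting a multiplication operator in the middle of the factorization, we will show that almost every one of these matrices is a multiple of the identity. For $n>d$ they must therefore vanish.

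The tools have precedents. Isolating the atomic part of a kernel is a technique from Kalton's work on $L_p$ \cite{Kalton78}. That multiplication by a smooth function commutes with the gradient up to a compact error was exploited by Bourgain \cite{Bourgain} and, in free spaces, by Mason \cite{Mason}. The operator $D$ below is in the spirit of Weaver's derivations \cite{Weaver}, and Lemma~\ref{lem:wiener} is a variant of Wiener's formula for the atoms of a measure.

By a \emph{kernel} we mean a family $(\mu_x)_{x\in\R^k}$ of matrices of signed Borel measures on $\R^l$, with uniformly bounded variations, such that $x\mapsto\int v\,d\mu_x$ is Borel for all $v\in C_0(\R^l)$. By the monotone class theorem, $(w,x)\mapsto\int F(w,x,y)\,d\mu_x(y)$ is then Borel for every bounded Borel function $F$, where $w$ is a Euclidean parameter. The first lemma is standard.

\begin{Lemma}\label{lem:kernel}
Let $\sigma$ be a finite Borel measure on $\R^k$, and let $U\colon C_c^\infty(\R^l)\to L_\infty(\sigma;\R^k)$ be a linear map with $\|Uh\|_\infty\le C\|\nabla h\|_\infty$. There is a kernel $(\mu_x)$ of $k\times l$ matrices such that, for each $h\in C_c^\infty(\R^l)$,
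\[
Uh(x)=\int d\mu_x(y)\,\nabla h(y)\quad\text{for $\sigma$-almost every }x.
\]
\end{Lemma}

\begin{proof}
Let $U_i$ be a coordinate of $U$. As $L_\infty(\sigma)$ is an injective Banach space, the map $\nabla h\mapsto U_ih$ extends to an operator $\widetilde U\colon C_0(\R^l;\R^l)\to L_\infty(\sigma)$. Choose Borel representatives of $\widetilde Uv$ for $v$ in a countable dense $\mathbb{Q}$-linear subspace. For $x$ outside a single Borel null set, $v\mapsto\widetilde Uv(x)$ is $\mathbb{Q}$-linear and bounded by $\|\widetilde U\|\,\|v\|_\infty$. The Riesz theorem represents it by an $\R^l$-valued measure, which we take as the $i$th row of $\mu_x$. On the null set we take this row to be zero. Measurability and the formula follow by uniform approximation.
\end{proof}

Fix $\chi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball, and smooth probability densities $\rho_k$ supported in $\{|y|\le1/k\}$. For $h\in\Lip_0(\R^d)$ put
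\[
R_kh=(\chi(\cdot/k)\,h)*\rho_k\in C_c^\infty(\R^d).
\]
Since $|h(y)|\le\Lip(h)|y|$, we have $\|\nabla R_kh\|_\infty\le C\Lip(h)$ with $C$ independent of $k$. Moreover, $\nabla R_kh=(\nabla h)*\rho_k$ on $\{|y|<k-1\}$, and $R_kh\to h$ weak*.

\begin{Definition}
An operator $T\colon\Lip_0(\R^d)\to\Lip_0(\R^n)$ is \emph{regular} if, for every $h$, the function $Th$ is the weak* limit of $(TR_kh)_k$ along $\UU$.
\end{Definition}

The adjoint of any operator from $\F(\R^n)$ to $\F(\R^d)$ is regular. Other regular operators will appear only in Corollary~\ref{cor:C1}.

\begin{Lemma}\label{lem:rep}
Let $T\colon\Lip_0(\R^d)\to\Lip_0(\R^n)$ be regular and let $\Omega\subset\R^n$ be an open ball. There are a finite positive Borel measure $\pi$ on $\Omega\times\R^d$, with second marginal $\sigma$, a bounded Borel map $a\colon\Omega\times\R^d\to\R^{n\times d}$, and an operator $D\colon\Lip_0(\R^d)\to L_\infty(\sigma;\R^d)$ with the following properties.
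\begin{enumerate}[label={(\roman*)},leftmargin=*,widest=iii]
\item\label{rep:ac} The first marginal of $\pi$ is absolutely continuous with respect to Lebesgue measure.
\item\label{rep:formula} For all $h\in\Lip_0(\R^d)$ and all bounded Borel functions $\psi$ on $\Omega$,
\[
\int_\Omega\psi\,\nabla Th\,dx=\int\psi(x)\,a(x,y)\,Dh(y)\,d\pi(x,y).
\]
\item\label{rep:leibniz} $D(\phi h)=\phi\,Dh+h\nabla\phi$ for all $h\in\Lip_0(\R^d)$ and $\phi\in C_c^\infty(\R^d)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:kernel} to $h\mapsto\nabla Th$ and Lebesgue measure on $\Omega$. With the resulting kernel $(\mu_x)$, define a matrix-valued measure on $\Omega\times\R^d$ by
\[
\Pi(F)=\int_\Omega\mu_x(\{y\colon(x,y)\in F\})\,dx.
\]
Let $\pi$ be the sum of the variations of its entries, and let $a=d\Pi/d\pi$. If $|E|=0$, then $\Pi$ vanishes on all Borel subsets of $E\times\R^d$. This gives \ref{rep:ac}.

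The functions $\nabla R_kh$ are continuous and bounded by $C\Lip(h)$. So we may define $Dh$ as their weak* limit along $\UU$ in $L_\infty(\sigma;\R^d)$, and $D$ is linear and bounded. By construction,
\[
\int_\Omega\psi\,\nabla TR_kh\,dx=\int\psi(x)\,a(x,y)\,\nabla R_kh(y)\,d\pi(x,y).
\]
Take limits along $\UU$. On the left we use that $T$ is regular. On the right we use that the second marginal of $\psi a\,\pi$ has a density in $L_1(\sigma)$. We obtain \ref{rep:formula}.

Finally, on any given compact set and for $k$ large,
\begin{multline*}
\nabla R_k(\phi h)-\phi\nabla R_kh-h\nabla\phi\\
=\big[(\phi\nabla h)*\rho_k-\phi\,((\nabla h)*\rho_k)\big]+\big[(h\nabla\phi)*\rho_k-h\nabla\phi\big].
\end{multline*}
The first bracket is bounded by $\Lip(\phi)\Lip(h)/k$, and the second tends to zero uniformly. Thus the left-hand side, which is uniformly bounded on $\R^d$, tends to zero at every point. Dominated convergence gives \ref{rep:leibniz}.
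\end{proof}

For $\xi\in\R^n\setminus\{0\}$ we write $\xi'=\xi/|\xi|$. Given an $n\times n$ matrix $\kappa$ of finite signed measures on $\R^n$, we put $\widehat\kappa(\xi)=\int e^{i\xi\cdot v}\,d\kappa(v)$.

\begin{Lemma}\label{lem:wiener}
Let $P\colon S^{n-1}\to\R^{n\times n}$ be continuous. If $P(\xi')\widehat\kappa(\xi)\xi'\to0$ as $|\xi|\to\infty$, then $P(\theta)\kappa(\{0\})\theta=0$ for all $\theta\in S^{n-1}$.
\end{Lemma}

\begin{proof}
Let $Q_t=t^2\theta+[-t,t]^n$. As $t\to\infty$, we have $|\xi|\to\infty$ and $\xi'\to\theta$ uniformly for $\xi\in Q_t$. Since $\widehat\kappa$ is bounded, $\sup_{\xi\in Q_t}|P(\theta)\widehat\kappa(\xi)\theta|\to0$. The mean of $\xi\mapsto e^{i\xi\cdot v}$ over $Q_t$ is $1$ if $v=0$, and has modulus at most $\min\{1,1/(t\max_j|v_j|)\}$ otherwise. By Fubini's theorem and dominated convergence, the mean of $\widehat\kappa$ over $Q_t$ tends to $\kappa(\{0\})$.
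\end{proof}

\begin{Theorem}\label{thm:rank}
Let $n>d\ge1$. Let $S\colon C_c^\infty(\R^n)\to\Lip_0(\R^d)$ be a linear map with $\Lip(Sg)\le C\|\nabla g\|_\infty$, and let $T\colon\Lip_0(\R^d)\to\Lip_0(\R^n)$ be regular. Suppose that $E\subset\R^n$ is a Borel set such that, for each $g\in C_c^\infty(\R^n)$, we have $\nabla TSg=\nabla g$ almost everywhere on $E$. Then $|E|=0$.
\end{Theorem}

\begin{proof}
We may assume that $E$ lies in an open ball $\Omega$. Let $\pi$, $\sigma$, $a$ and $D$ be as in Lemma~\ref{lem:rep}. Lemma~\ref{lem:kernel} provides a kernel $(\nu_y)_{y\in\R^d}$ of $d\times n$ matrices of measures on $\R^n$ such that, for each $g\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:nu}
DSg(y)=\int d\nu_y(z)\,\nabla g(z)\quad\text{for $\sigma$-almost every }y.
\end{equation}
The map $b(x,y)=\nu_y(\{x\})\in\R^{d\times n}$ is bounded and Borel. We extend all our linear maps to complex-valued functions by linearity.

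\emph{Step 1: plane waves.} Fix a real function $\eta\in C_c^\infty(\R^n)$ equal to $1$ on $\Omega$. For $|\xi|\ge1$ put
\[
g_\xi(z)=\frac{\eta(z)e^{i\xi\cdot z}}{i|\xi|},\qquad h_\xi=Sg_\xi.
\]
Then $\nabla g_\xi(z)=\eta(z)e^{i\xi\cdot z}\xi'+O(1/|\xi|)$ uniformly in $z$, and the error term vanishes on $\Omega$. For real bounded Borel functions $\psi$ on $\Omega$ and $\phi$ on $\R^d$, define
\[
I_{\psi,\phi}(\xi)=\int e^{-i\xi\cdot x}\psi(x)\phi(y)\,a(x,y)\,Dh_\xi(y)\,d\pi(x,y)\in\mathbb{C}^n.
\]
Define also an $n\times n$ matrix of finite signed measures on $\R^n$ by
\[
\kappa_{\psi,\phi}(F)=\int\psi(x)\phi(y)\,a(x,y)\left(\int_{x+F}\eta(z)\,d\nu_y(z)\right)d\pi(x,y).
\]
Since $\sigma$ is the second marginal of $\pi$, we may substitute \eqref{eq:nu} in $I_{\psi,\phi}$. This gives
\begin{equation}\label{eq:symbol}
I_{\psi,\phi}(\xi)=\widehat\kappa_{\psi,\phi}(\xi)\,\xi'+O(1/|\xi|).
\end{equation}
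Since $\eta=1$ on $\Omega$,
\begin{equation}\label{eq:atom}
\kappa_{\psi,\phi}(\{0\})=\int\psi(x)\phi(y)\,a(x,y)\,b(x,y)\,d\pi(x,y).
\end{equation}

\emph{Step 2: if $\psi\in C_c^\infty(\Omega)$ and $\phi\in C_c^\infty(\R^d)$, the matrix \eqref{eq:atom} is a multiple of the identity.} Put $u_\xi=T(\phi h_\xi)$. The functions $h_\xi$ vanish at $0$ and are uniformly Lipschitz, and hence the same holds for the functions $u_\xi$. By parts \ref{rep:formula} and \ref{rep:leibniz} of Lemma~\ref{lem:rep},
\begin{equation}\label{eq:one}
\int e^{-i\xi\cdot x}\psi\nabla u_\xi\,dx=I_{\psi,\phi}(\xi)+\int e^{-i\xi\cdot x}G_\xi(x,y)\,d\pi(x,y),
\end{equation}
where $G_\xi(x,y)=\psi(x)h_\xi(y)\,a(x,y)\nabla\phi(y)$. On the other hand, integrating by parts,
\begin{equation}\label{eq:two}
\int e^{-i\xi\cdot x}\psi\nabla u_\xi\,dx=i\xi\int e^{-i\xi\cdot x}\psi u_\xi\,dx-\int e^{-i\xi\cdot x}u_\xi\nabla\psi\,dx.
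\end{equation}

We claim that the last integrals in \eqref{eq:one} and \eqref{eq:two} tend to zero as $|\xi|\to\infty$. If $G\in L_1(\pi;\mathbb{C}^n)$, the first marginal of $G\pi$ is absolutely continuous by Lemma~\ref{lem:rep}\,\ref{rep:ac}. So $\int e^{-i\xi\cdot x}G\,d\pi\to0$ by the Riemann--Lebesgue lemma, and the convergence is uniform for $G$ in a norm-compact set. By the Arzel\`a--Ascoli theorem, the family $(h_\xi\nabla\phi)_\xi$ is relatively compact in the uniform norm. Hence $(G_\xi)_\xi$ is relatively compact in $L_1(\pi;\mathbb{C}^n)$, which proves the claim for \eqref{eq:one}. The same argument applies to the family $(u_\xi\nabla\psi)_\xi$ in $L_1(\Omega;\mathbb{C}^n)$.

Let $P(\theta)=\Id-\theta\theta^{\mathsf T}$ be the orthogonal projection onto $\theta^\perp$. As $P(\xi')\xi=0$, comparing \eqref{eq:one} with \eqref{eq:two} yields $P(\xi')I_{\psi,\phi}(\xi)\to0$. By \eqref{eq:symbol} and Lemma~\ref{lem:wiener}, every unit vector is an eigenvector of $\kappa_{\psi,\phi}(\{0\})$. So this matrix is a multiple of the identity.

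\emph{Step 3: $ab=0$ almost everywhere with respect to $\pi$.} Let $\ell$ be a linear functional on $\R^{n\times n}$ with $\ell(\Id)=0$. By Step 2, the finite signed measure $\ell(ab)\,\pi$ annihilates all the products $\psi(x)\phi(y)$ with $\psi\in C_c^\infty(\Omega)$ and $\phi\in C_c^\infty(\R^d)$. These span a dense subspace of $C_0(\Omega\times\R^d)$, so $\ell(ab)=0$ almost everywhere. Letting $\ell$ run through a basis of the annihilator of $\Id$, we see that $a(x,y)b(x,y)$ is a multiple of the $n\times n$ identity matrix for $\pi$-almost every $(x,y)$. Its rank is at most $d<n$, so it is zero.

\emph{Step 4: conclusion.} Take $\psi=\mathbf 1_E$ and $\phi=1$, and write $\kappa=\kappa_{\psi,\phi}$. By Step 3 and \eqref{eq:atom}, $\kappa(\{0\})=0$. By Lemma~\ref{lem:rep}\,\ref{rep:formula} and the hypothesis on $E$,
\[
I_{\psi,\phi}(\xi)=\int_Ee^{-i\xi\cdot x}\,\nabla TSg_\xi(x)\,dx=|E|\,\xi'.
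\]
Let $\kappa_0$ be the point mass at the origin with value $|E|\,\Id$. In view of \eqref{eq:symbol}, Lemma~\ref{lem:wiener} applies to $\kappa-\kappa_0$ with $P\equiv\Id$. It gives $\kappa(\{0\})=|E|\,\Id$. Hence $|E|=0$.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{thm:main}
Let $0<p\le1$ and $n>d\ge1$. If the closure of $\NN\subset\R^n$ has positive Lebesgue measure and $\MM\subset\R^d$, then $\F_p(\NN)$ is not complemented in $\F_p(\MM)$. In particular, $\F_p(\R^n)\not\simeq\F_p(\R^d)$.
\end{Theorem}

\begin{proof}
By \ref{A:env} and \ref{A:doubling} it is enough to treat $p=1$ and $\MM=\R^d$. We may assume that $\NN$ is closed and contains the origin. Suppose that $A\colon\F(\NN)\to\F(\R^d)$ and $B\colon\F(\R^d)\to\F(\NN)$ satisfy $BA=\Id$. Let $L\colon\F(\NN)\to\F(\R^n)$ be the canonical map, and let $P$ be a left inverse of $L$ given by \ref{A:doubling}. Put $T=(AP)^*$ and $S=(LB)^*$. Then $T$ is regular and $TS=(LP)^*$. Thus, for $g\in C_c^\infty(\R^n)$,
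\[
TSg(x)=\langle LP\delta(x),g\rangle=g(x)-g(0),\quad x\in\NN.
\]
The gradient of a Lipschitz function vanishes almost everywhere on each of its level sets, so $\nabla TSg=\nabla g$ almost everywhere on $\NN$. Theorem~\ref{thm:rank} gives $|\NN|=0$, a contradiction.
\end{proof}

The first part of the next corollary answers \cite[Question 4.4]{Source}. The second settles a question recorded, and partially answered, in \cite[\S1.1]{Mason}.

\begin{Corollary}
Let $0<p\le1$ and $d\in\N$. Then $\F_p(\R^{d+1})\not\simeq\F_p(S^d)$. Moreover, if $X$ is a Banach space with $\F_p(X)\simeq\F_p(\R^d)$, then $\dim X=d$.
\end{Corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main} and \ref{A:iso}. The theorem also excludes $\dim X<d$. If $\dim X>d$, then $\F_p(\R^{d+1})$ is complemented in $\F_p(X)$ by \ref{A:doubling}, and the theorem applies again.
\end{proof}

\begin{Corollary}\label{cor:C1}
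If $n>d\ge1$, then $C^1([0,1]^n)$ is not complemented in $C^1([0,1]^d)$.
\end{Corollary}

\begin{proof}
Let $X_d=\{h\in C^1([0,1]^d)\colon h(0)=0\}$. The functions of the first variable form a complemented copy of $C[0,1]\simeq C[0,1]\oplus\R$ in $X_d$, so $X_d\simeq C^1([0,1]^d)$. Suppose then that $S_0\colon X_n\to X_d$ and $T_0\colon X_d\to X_n$ satisfy $T_0S_0=\Id$. Let $\mathcal E\colon X_d\to C_c^1(\R^d)$ be a linear extension operator, bounded for the $C^1$-norms, and let $r$ be the nearest point retraction of $\R^n$ onto $[0,1]^n$. For $g\in C_c^\infty(\R^n)$ and Lipschitz $h\in C^1(\R^d)$ put
\[
Sg=\mathcal ES_0\big(g|_{[0,1]^n}-g(0)\big),\qquad T_1h=\big(T_0(h|_{[0,1]^d}-h(0))\big)\circ r.
\]
For $h\in\Lip_0(\R^d)$, let $Th$ be the weak* limit of $(T_1R_kh)_k$ along $\UU$. If $h$ is of class $C^1$, then $\nabla R_kh\to\nabla h$ uniformly on $[0,1]^d$, so $Th=T_1h$. Therefore $T$ is regular, and $TSg=g-g(0)$ on $[0,1]^n$. This contradicts Theorem~\ref{thm:rank}.
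\end{proof}

\section{The space $\F_p(\Z^n)$ is not isomorphic to $\F_p(\Z^d)$ for $p<1$}\label{sec:Zn}
\noindent To deal with grids we rescale them and pass to an ultrapower. In general this destroys the weak* continuity that made $T$ regular. For $p<1$, however, a bounded vector of $\F_p(\R^d)$ is close in $\F(\R^d)$ to a combination of boundedly many molecules, and this confines the limit to a copy of $\F(\R^d)$.

Let $\F(\R^d)_\UU$ be the Banach space ultrapower, and let $[\gamma_k]$ denote the class of a bounded sequence $(\gamma_k)$. Let $\mathcal Z$ be the closed linear span of the classes of all sequences of molecules. The following lemma is modelled on the profile decompositions of concentration-compactness theory (see \cite{Gerard}).

\begin{Lemma}\label{lem:profiles}
Every separable subset of $\mathcal Z$ lies in a subspace of $\mathcal Z$ isomorphic to $\F(\R^d)$.
\end{Lemma}

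\begin{proof}
All limits are taken along $\UU$, and ``most $k$'' means all $k$ in some member of $\UU$. A \emph{frame} is a sequence $\alpha=(c_k,r_k)_k$ in $\R^d\times(0,\infty)$. It defines linear isometries $W_{\alpha,k}$ of $\F(\R^d)$ by
\[
W_{\alpha,k}\delta(y)=\frac{\delta(c_k+r_ky)-\delta(c_k)}{r_k},
\]
and an isometric embedding $W_\alpha\gamma=[W_{\alpha,k}\gamma]$ of $\F(\R^d)$ into $\mathcal Z$. Call two frames $(c_k,r_k)_k$ and $(c'_k,r'_k)_k$ equivalent if $0<\lim r'_k/r_k<\infty$ and $\lim|c'_k-c_k|/r_k<\infty$. Let $\mathcal A$ consist of one frame from each of the infinitely many equivalence classes.

The ranges of the maps $W_\alpha$, $\alpha\in\mathcal A$, span a dense subspace of $\mathcal Z$. Indeed, given molecules $m(u_k,v_k)$, let $\alpha=(c_k,r_k)_k\in\mathcal A$ be equivalent to $(u_k,|u_k-v_k|)_k$. The limits $u=\lim(u_k-c_k)/r_k$ and $v=\lim(v_k-c_k)/r_k$ exist and are distinct, and $[m(u_k,v_k)]=W_\alpha m(u,v)$. It therefore suffices to prove that
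\begin{equation}\label{eq:l1}
\Big\|\sum_{i=1}^sW_{\alpha_i}\gamma_i\Big\|\ge\frac12\sum_{i=1}^s\|\gamma_i\|
\end{equation}
for distinct $\alpha_i=(c^i_k,r^i_k)_k\in\mathcal A$ and finitely supported $\gamma_i$. For then $\mathcal Z$ is isomorphic to an $\ell_1$-sum of copies of $\F(\R^d)$, a separable subset involves only countably many summands, and \ref{A:iso} applies.

Let $F_i$ be a finite set containing $0$, the support of $\gamma_i$, and those limits $\lim(c^j_k-c^i_k)/r^i_k$, $j\ne i$, that exist in $\R^d$. Take a $1$-Lipschitz function that norms $\gamma_i$. Keep its values on $F_i$, extend them as constants to small balls around the points of $F_i$, and assign the value $0$ outside a large ball. If the radii are small and large enough, respectively, the resulting function is $2$-Lipschitz. McShane's theorem extends it to a compactly supported $2$-Lipschitz function $h_i$ on $\R^d$, constant near each point of $F_i$, with $\langle\gamma_i,h_i\rangle=\|\gamma_i\|$.

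Choose $R$ so that all the sets $F_i$ and the supports of all the $h_i$ lie in the open ball $B(0,R)$. Put
\[
h_{i,k}(y)=r^i_k\,h_i\big((y-c^i_k)/r^i_k\big),\qquad B_{i,k}=B(c^i_k,Rr^i_k).
\]
Consider two distinct indices, labelled so that $r^j_k\le r^i_k$ for most $k$. If $\lim|c^j_k-c^i_k|/r^i_k=\infty$, then $B_{i,k}$ and $B_{j,k}$ are disjoint for most $k$. Otherwise $(c^j_k-c^i_k)/r^i_k$ tends to a point of $F_i$ and, the frames being inequivalent, $\lim r^j_k/r^i_k=0$. In both cases, for most $k$, the function $h_{i,k}$ is constant on $B_{j,k}$. So $\nabla h_{i,k}$ and $\nabla h_{j,k}$ are disjointly supported, and $\langle W_{\alpha_j,k}\gamma_j,h_{i,k}\rangle=0$. The remaining pairing $\langle W_{\alpha_i,k}\gamma_i,h_{j,k}\rangle$ vanishes for most $k$ in the first case, and is $O(r^j_k/r^i_k)$ in the second.

It follows that $H_k=\sum_ih_{i,k}$ is $2$-Lipschitz for most $k$, and that
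\[
\lim\Big\langle\sum_iW_{\alpha_i,k}\gamma_i,H_k\Big\rangle=\sum_i\|\gamma_i\|.
\]
This proves \eqref{eq:l1}.
\end{proof}

Let $J\colon\F_p(\R^d)\to\F(\R^d)$ be the linearization of $\delta\colon\R^d\to\F(\R^d)$.

\begin{Lemma}\label{lem:sparse}
If $0<p<1$ and $(\gamma_k)$ is bounded in $\F_p(\R^d)$, then $[J\gamma_k]\in\mathcal Z$.
\end{Lemma}

\begin{proof}
We may assume that each $\gamma_k$ is finitely supported and has norm less than $1$. Write $J\gamma_k=\sum_ia_{k,i}m_{k,i}$, where the $m_{k,i}$ are molecules, $(|a_{k,i}|)_{i=1}^\infty$ is non-increasing, and $\sum_i|a_{k,i}|^p\le1$. Then $|a_{k,i}|\le i^{-1/p}$, so
\[
\sum_{i>N}|a_{k,i}|\le N^{-(1-p)/p},\quad N\in\N.
\]
Hence $[J\gamma_k]$ is within $N^{-(1-p)/p}$ of $\sum_{i\le N}(\lim_\UU a_{k,i})[m_{k,i}]\in\mathcal Z$.
\end{proof}

The next statement, read with $n=1$ and $d=0$, is \ref{A:notlp}.

\begin{Theorem}\label{thm:grids}
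Let $0<p<1$ and $n>d\ge1$. Let $\MM$ be a metric space in which the grids $\N_k^n$, $k\in\N$, embed with uniformly bounded distortion. Then $\F_p(\MM)$ is not isomorphic to a locally complemented subspace of $\F_p(\R^d)\oplus L_p(\mu)$ for any measure $\mu$.
\end{Theorem}

\begin{proof}
Suppose that $\F_p(\MM)\simeq X$, where $X$ is locally complemented in $Y=\F_p(\R^d)\oplus L_p(\mu)$. Put $G_k=k^{-1}\N_k^n\subset[0,1]^n$. The copies of the grids in $\MM$ are uniformly doubling. So \ref{A:doubling} gives uniformly bounded operators $A_k\colon\F_p(G_k)\to X$ and $B_k\colon X\to\F_p(G_k)$ with $B_kA_k=\Id$. As $\F_p(G_k)$ is finite-dimensional, the maps $B_kP_{V,\varepsilon}$ have a pointwise limit along an ultrafilter on the pairs $(V,\varepsilon)$ for which $V$ increases to $Y$ and $\varepsilon\to0$. These limits are uniformly bounded extensions of the operators $B_k$ to $Y$, and we keep the same name for them.

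The ranges of the $A_k$ span a separable space, so we may assume that $\mu$ is $\sigma$-finite. Then $L_p(\mu)=\ell_p(\Gamma)\oplus L_p(\mu_0)$ with $\Gamma$ at most countable and $\mu_0$ non-atomic. Since $L_p(\mu_0)$ has trivial dual, each $B_k$ vanishes on it, and we can discard this summand. By \ref{A:lp} we may thus assume that $Y=\F_p(\R^d)$.

Let $r$ be the nearest point retraction of $\R^n$ onto $[0,1]^n$, and let $q_k(x)$ be a point of $G_k$ nearest to $r(x)$. Since $q_k(x)\to r(x)$, the formula
\[
f(x)=[JA_k\delta(q_k(x))],\quad x\in\R^n,
\]
defines a Lipschitz map with $f(0)=0$. By Lemmas~\ref{lem:sparse} and~\ref{lem:profiles}, there is an isomorphic embedding $W\colon\F(\R^d)\to\mathcal Z$ whose range contains $f(\R^n)$. Let $A\colon\F(\R^n)\to\F(\R^d)$ be the linearization of $W^{-1}\circ f$, and put $T=A^*$.

Given $g\in C_c^\infty(\R^n)$, let $g_k^*$ be the functional on $\F_p(G_k)$ that linearizes $g-g(0)$, and put $S_kg=g_k^*\circ B_k\circ\delta\in\Lip_0(\R^d)$. Then $\Lip(S_kg)\le\|B_k\|\,\|\nabla g\|_\infty$, and $\langle J\gamma,S_kg\rangle=g_k^*(B_k\gamma)$ for all $\gamma\in\F_p(\R^d)$. Let $Sg\in\F(\R^d)^*$ be the composition of $W$ with the functional $[\gamma_k]\mapsto\lim_\UU\langle\gamma_k,S_kg\rangle$. The map $S$ is linear, $\Lip(Sg)\le C\|\nabla g\|_\infty$, and for $x\in[0,1]^n$,
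\[
TSg(x)=\lim_\UU\langle JA_k\delta(q_k(x)),S_kg\rangle=\lim_\UU g(q_k(x))-g(0)=g(x)-g(0).
\]
This contradicts Theorem~\ref{thm:rank}.
\end{proof}

The following consequence answers \cite[Question 4.3]{Source} for all $p<1$.

\begin{Corollary}
Let $0<p<1$ and $n>d\ge1$. Neither $\F_p(\Z^n)$ nor $\F_p(\N^n)$ is complemented in $\F_p(\MM)$ for any $\MM\subset\R^d$. In particular, $\F_p(\Z^n)\not\simeq\F_p(\Z^d)$ and $\F_p(\N^n)\not\simeq\F_p(\N^d)$.
\end{Corollary}

\begin{proof}
Combine Theorem~\ref{thm:grids} with \ref{A:doubling}.
\end{proof}

We close the section by showing that, for $p<1$, embeddings alone cannot detect the dimension. The proof uses randomly shifted grids, as in probabilistic embeddings into trees (cf.\ \cite{Bartal}). A related summation over scales appears in \cite[\S3]{AAC}.

\begin{Theorem}\label{thm:embed}
Let $0<p<1$ and $d\in\N$. Then $\F_p(\R^d)$ is isomorphic to a subspace of $\ell_p$, and hence to a subspace of $\F_p(\MM)$ for every infinite metric space $\MM$.
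\end{Theorem}

\begin{proof}
By \ref{A:iso} and \ref{A:lp}, it suffices to embed $\F_p([0,1]^d)$ in $\ell_p$. The constants $C$ below depend only on $p$ and $d$. Put $\omega(t)=\min\{1,\max\{0,t\}\}$. For $k\ge0$, $s\in\Sigma_k:=\{0,\dots,2^k-1\}^d$ and $j\in\Z^d$, let
\[
\lambda_{k,s,j}(x)=\prod_{i=1}^d\Big(\omega(4^kx_i-s_i-2^kj_i)-\omega\big(4^kx_i-s_i-2^k(j_i+1)\big)\Big).
\]
The vector $\lambda_{k,s}(x)=(\lambda_{k,s,j}(x))_j\in\ell_p(\Z^d)$ has non-negative entries with sum $1$. At most $2^d$ of them are nonzero, and these satisfy $|x-2^{-k}j|\le C2^{-k}$.

Let $t=|x-y|$. If $d=1$, then
\[
\sum_{s\in\Sigma_k}\|\lambda_{k,s}(x)-\lambda_{k,s}(y)\|^p\le2\sum_{l\in\Z}|\omega(4^kx-l)-\omega(4^ky-l)|^p.
\]
At most $4^kt$ terms of the last sum equal $1$. At most two others are nonzero, and each of them is at most $(4^kt)^p$. Changing one tensor factor at a time, we deduce for every $d$ that
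\begin{equation}\label{eq:shift}
\frac{2^{-kp}}{\#\Sigma_k}\sum_{s\in\Sigma_k}\|\lambda_{k,s}(x)-\lambda_{k,s}(y)\|^p\le C\big(2^{k(1-p)}t+2^{-k(1-p)}t^p\big).
\end{equation}
Define a map $\Phi$ from $[0,1]^d$ into an $\ell_p$-space over a countable set by
\[
\Phi(x)=\left(\frac{2^{-k}\,\lambda_{k,s}(x)\otimes\lambda_{k+1,s'}(x)}{(\#\Sigma_k\,\#\Sigma_{k+1})^{1/p}}\right)_{k\ge0,\ s\in\Sigma_k,\ s'\in\Sigma_{k+1}}.
\]
Using \eqref{eq:shift} when $2^kt\le1$, and the boundedness of $\lambda_{k,s}$ otherwise, we get
\begin{align*}
\|\Phi(x)-\Phi(y)\|^p&\le C\sum_{2^kt\le1}\big(2^{k(1-p)}t+2^{-k(1-p)}t^p\big)+C\sum_{2^kt>1}2^{-kp}\\
&\le Ct^p.
\end{align*}
Let $U$ be the linearization of $\Phi-\Phi(0)$. We show that $U$ is bounded below.

Let $\gamma=\sum_la_l\delta(x_l)$ be finitely supported. As $\delta(0)=0$, we may assume that $\sum_la_l=0$. With $c_{k,s,s'}=\sum_la_l\,\lambda_{k,s}(x_l)\otimes\lambda_{k+1,s'}(x_l)$ we then have
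\[
\|U\gamma\|^p=\sum_{k\ge0}\frac{2^{-kp}}{\#\Sigma_k\,\#\Sigma_{k+1}}\sum_{s,s'}\|c_{k,s,s'}\|^p.
\]
Let $z_{k,j}$ be the point of $[0,1]^d$ nearest to $2^{-k}j$, and put
\[
\gamma_{k,s}=\sum_{l,j}a_l\,\lambda_{k,s,j}(x_l)\,\delta(z_{k,j}).
\]
Then $\|\gamma-\gamma_{k,s}\|^p\le C2^{-kp}\sum_l|a_l|^p$, and
\[
\gamma_{k+1,s'}-\gamma_{k,s}=\sum_{j,j'}c_{k,s,s'}(j,j')\big(\delta(z_{k+1,j'})-\delta(z_{k,j})\big).
\]
In the nonzero terms $|z_{k+1,j'}-z_{k,j}|\le C2^{-k}$, so
\[
\|\gamma_{k+1,s'}-\gamma_{k,s}\|^p\le C2^{-kp}\|c_{k,s,s'}\|^p.
\]
Likewise, $\gamma_{0,0}=\sum_{j,j'}c_{0,0,s'}(j,j')\delta(z_{0,j})$ satisfies $\|\gamma_{0,0}\|^p\le C\|c_{0,0,s'}\|^p$. Hence, for every $N\in\N$ and every choice of $s_k\in\Sigma_k$,
\[
\|\gamma\|^p\le C\sum_{k=0}^{N-1}2^{-kp}\|c_{k,s_k,s_{k+1}}\|^p+C2^{-Np}\sum_l|a_l|^p.
\]
Averaging over $(s_0,\dots,s_N)$ and letting $N\to\infty$ gives $\|\gamma\|^p\le C\|U\gamma\|^p$.
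\end{proof}

\section{Schauder bases in $\F_p(\MM)$ for $\MM\subset\R^d$}\label{sec:basis}
\noindent We will enlarge $\MM$ by the vertices of the dyadic cubes that meet it. The free $p$-space of the larger set is spanned by a subsequence of the basis from \cite{Source}. The added points are spaced as in a Whitney decomposition, and the first lemma shows that such points do not change the isomorphism class.

\begin{Lemma}\label{lem:whitney}
Let $0<p\le1$, let $\MM\subset\R^d$ be closed and infinite, and put $\rho=\dist(\cdot,\MM)$. Let $W\subset\R^d\setminus\MM$ be finite or countable, and suppose that there is $C$ with
\[
\min\{\rho(v),\rho(w)\}\le C|v-w|,\quad v,w\in W,\ v\ne w.
\]
Then $\F_p(\MM\cup W)\simeq\F_p(\MM)$.
\end{Lemma}

\begin{proof}
Take the base point in $\MM$. Let $L\colon\F_p(\MM)\to\F_p(\MM\cup W)$ be the canonical map, and let $P$ be a left inverse given by \ref{A:doubling}. Define $q\colon\MM\cup W\to\ell_p(W)$ by $q=0$ on $\MM$ and $q(v)=\rho(v)e_v$ for $v\in W$. For distinct $v,w\in W$ we have $\max\{\rho(v),\rho(w)\}\le(C+1)|v-w|$, so $q$ is Lipschitz. Its linearization satisfies $T_qL=0$.

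For $v\in W$ pick $v'\in\MM$ with $|v-v'|=\rho(v)$. The vectors
\[
z_v=\frac{(\Id-LP)\delta(v)}{\rho(v)}=(\Id-LP)\frac{\delta(v)-\delta(v')}{|v-v'|}
\]
are uniformly bounded, so $e_v\mapsto z_v$ defines an operator $U$ on $\ell_p(W)$. We have $PU=0$ and $T_qU=\Id$. Evaluating at each $\delta(x)$ shows that $LP+UT_q=\Id$. Hence $(P,T_q)$ is an isomorphism of $\F_p(\MM\cup W)$ onto $\F_p(\MM)\oplus\ell_p(W)$, and \ref{A:lp} finishes the proof.
\end{proof}

A general reduction of free $p$-spaces to bounded metric spaces was given in \cite{AACD4}. We need a version that stays within Euclidean spaces.

\begin{Lemma}\label{lem:inversion}
Let $0<p\le1$ and let $\MM\subset\R^d$ be closed and infinite. There is an infinite compact set $K\subset\R^{d+1}$ with $\F_p(\MM)\simeq\F_p(K)$.
\end{Lemma}

\begin{proof}
On $\R^{d+1}$ put $\iota(x)=x/|x|^2$ and $\iota(0)=0$. Given $0\in\NN\subset\R^{d+1}$, define $f\colon\NN\to\F_p(\iota(\NN))$ by $f(x)=|x|^2\delta(\iota x)$. Then $\|f(x)\|=|x|$. For $0<|x|\le|y|$,
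\[
f(x)-f(y)=|x|^2\big(\delta(\iota x)-\delta(\iota y)\big)-(|y|^2-|x|^2)\,\delta(\iota y).
\]
Since $|\iota x-\iota y|=|x-y|/(|x||y|)$, the two terms have norms at most $|x-y|$ and $2|x-y|$. So $f$ is Lipschitz. The same construction on $\iota(\NN)$ gives the inverse of $T_f$, because $|x|\,|\iota x|=1$ for $x\ne0$. Thus $\F_p(\NN)\simeq\F_p(\iota(\NN))$.

Now take $\NN=\{0\}\cup(\MM\times\{1\})$. Then $K=\iota(\NN)$ is compact, and $\F_p(\NN)\simeq\F_p(\MM)$ by Lemma~\ref{lem:whitney}.
\end{proof}

\begin{Theorem}\label{thm:basis}
Let $0<p\le1$ and $d\in\N$. Then $\F_p(\MM)$ has a Schauder basis for every infinite set $\MM\subset\R^d$.
\end{Theorem}

\begin{proof}
After taking the closure, applying Lemma~\ref{lem:inversion} and a similarity, and renaming the dimension, we may assume that $\MM$ is a compact subset of $[0,1]^d$.

Put $V_k=[0,1]^d\cap2^{-k}\Z^d$ for $k\ge0$. Let $f(x)=\delta(x)$ for $x\in V_0\setminus\{0\}$. For $k\ge1$ and $x\in V_k\setminus V_{k-1}$, let
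\begin{equation}\label{eq:basis}
f(x)=\delta(x)-\sum_{v\in V_{k-1}}\Big(\prod_{i=1}^d\max\{0,1-2^{k-1}|x_i-v_i|\}\Big)\delta(v).
\end{equation}
By \cite[Theorem 3.8]{Source}, these vectors, listed so that $k$ is non-decreasing, form a Schauder basis of $\F_p([0,1]^d)$.

Let $V$ be the set of all vertices of the closed dyadic subcubes of $[0,1]^d$ that meet $\MM$. Clearly $V_0\subset V$. Let $k\ge 1$ and $x\in V\cap(V_k\setminus V_{k-1})$. Then $x$ is a vertex of a dyadic cube that meets $\MM$, necessarily of side at most $2^{-k}$. The dyadic cube $Q$ of side $2^{-k+1}$ containing that cube also meets $\MM$. Since $x\in Q$, only vertices of $Q$ have nonzero coefficients in the sum in \eqref{eq:basis}, and they all belong to $V$. By induction on $k$,
\[
\spn\{f(x)\colon x\in V\cap V_k,\ x\ne0\}=\spn\{\delta(x)\colon x\in V\cap V_k\}.
\]
A subsequence of a Schauder basis is a basis of its closed span. So the closed span of $\delta(V)$ has a basis, and by \ref{A:doubling} this span is isomorphic to $\F_p(V)$. As $V$ is dense in $\MM\cup V$, the space $\F_p(\MM\cup V)$ has a basis.

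It remains to apply Lemma~\ref{lem:whitney} to $W=V\setminus\MM$. Let $v\ne w$ be vertices of dyadic cubes that meet $\MM$, of sides $2^{-k}$ and $2^{-l}$ respectively, where $k\ge l$. Both points lie in $2^{-k}\Z^d$, so
\[
\dist(v,\MM)\le\sqrt d\,2^{-k}\le\sqrt d\,|v-w|.
\]
Therefore $\F_p(\MM)\simeq\F_p(\MM\cup V)$.
\end{proof}

\section{Open problems}
\noindent Lemma~\ref{lem:sparse} needs $p<1$, and Theorem~\ref{thm:rank} needs $T$ to be regular. For these reasons our arguments do not reach the case $p=1$ of \cite[Question 4.3]{Source}. Since $\Lip_0(\Z^d)\simeq\Lip_0(\R^d)$ by \cite{CCD}, a negative answer to the second question below would give a negative answer to the first.

\begin{Question}
Let $n>d\ge2$. Is $\F(\Z^n)$ isomorphic to $\F(\Z^d)$? Is $\Lip_0(\R^n)$ isomorphic to $\Lip_0(\R^d)$?
\end{Question}

By Theorem~\ref{thm:embed}, the spaces $\F_p(\R^d)$, $d\in\N$, embed in one another when $p<1$. For $p=1$ this fails by \cite{NS}, but that result concerns only the target $\F(\R)$.

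\begin{Question}
Is $\F(\R^3)$ isomorphic to a subspace of $\F(\R^2)$?
\end{Question}

The proof of Theorem~\ref{thm:basis} depends on multilinear interpolation over nested cubes, for which we know no substitute in general doubling spaces.

\begin{Question}
Let $0<p\le1$. Does $\F_p(\MM)$ have a Schauder basis for every infinite doubling metric space $\MM$?
\end{Question}

\end{document}
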